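\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\DG}{\Delta_\Gamma}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}

\title[Sharp thresholds for simple connectivity]{Sharp thresholds for simple connectivity of random complexes and random graph products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact point at which the fundamental group of the flag complex of an Erd\H{o}s--R\'enyi graph collapses. If $np^3$ tends to a positive constant $\lambda$, then with probability tending to one this group has an infinite hyperbolic quotient when $\lambda<4/27$ and is trivial when $\lambda>4/27$. The same method shows that the Linial--Meshulam complex becomes simply connected at $np^2=27/256$, as conjectured by Luria and Peled. We deduce that $np^3=4/27$ is the sharp threshold for random right-angled Coxeter and Artin groups to be simply connected at infinity, and for random Bestvina--Brady groups to be finitely presented.
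\end{abstract}

\maketitle

\section{Introduction}

A model of random groups typically has two phases. When there are few relations the group is infinite and hyperbolic, and when there are many it collapses. In Gromov's model the change occurs at density $1/2$; see \cite{Gr93}, \cite{Oll}. This determines the exponent of the critical number of relations. Locating a collapse to within a factor $1+o(1)$ is harder, because the isoperimetric constants that certify hyperbolicity degenerate as the transition is approached.

A random graph $\G\in G(n,p)$ gives rise to groups in two ways. One may form a graph product over $\G$, such as the right-angled Coxeter or Artin group. Charney and Farber \cite{CF} found the thresholds for hyperbolicity of graph products of finite groups, and later work has treated cohomology \cite{DK} and relative hyperbolicity \cite{BCF}. One may also take the fundamental group of the flag complex $\DG$. The two constructions are linked: whether the right-angled groups are simply connected at infinity is decided by the fundamental groups of $\DG$ and some of its subcomplexes.

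Kahle \cite{Kah} proved that $\DG$ is simply connected when $np^3\ge(3+\varepsilon)\log n$, and the logarithm was removed by Cohen Antonir, Peled, Shapira, Tyomkyn and Zhukovskii \cite{CPSTZ}. In the other direction, Babson \cite{Bab} and Costa, Farber and Horak \cite{CFH} showed that $\pi_1(\DG)$ is a non-trivial hyperbolic group when $p=n^{-\alpha}$ with $1/3<\alpha<1$.

The random $2$-complexes of Linial and Meshulam \cite{LM} have a parallel history. Babson, Hoffman and Kahle \cite{BHK} showed that the threshold for simple connectivity is $n^{-1/2+o(1)}$. Kor\'andi, Peled and Sudakov \cite{KPS} gave an upper bound of order $n^{-1/2}$. Luria and Peled \cite{LP} improved it to $np^2=27/256$ and conjectured that this value is sharp. To our knowledge, the lower bounds in both models have remained short by a factor $n^{o(1)}$, so that even the order of the threshold was unknown.

This paper has two aims. The first is to determine the sharp threshold in both models. The second is to apply the result to random graph products.

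As in \cite{Oll} and \cite{BHK}, we sort the faces of a van Kampen diagram by multiplicity and then use a local-to-global principle. Three further ideas let this argument reach the critical constant. We weight the multiplicities by a concave function, which gives a subquadratic isoperimetric inequality with a polylogarithmic constant. We collapse the dense subcomplexes, so that they never need to be classified. Finally, we mark and prune triangulated surfaces before counting them. The constants come from Tutte's enumeration of triangulations \cite{Tut}, whose relevance was discovered in \cite{LP}.

\section{The collapse of random fundamental groups}

In the model $G(n,p)$, each pair of vertices from $\{1,\dots,n\}$ is an edge independently with probability $p=p(n)$. The \emph{flag complex} $\DG$ has a simplex for every clique of $\G$. In the Linial--Meshulam model $Y(n,p)$, all edges on $\{1,\dots,n\}$ are present and each triangle is included independently with probability $p$. We write \emph{a.a.s.} for ``with probability tending to one as $n\to\infty$''.

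\begin{theorem}\label{flag}
Fix $\lambda>0$ and let $\G\in G(n,p)$.
\begin{enumerate}
\item If $\lambda<4/27$, $np^3\le\lambda$ and $np\ge2\log n$, then $\pi_1(\DG)$ has an infinite hyperbolic quotient, a.a.s.
\item If $\lambda>4/27$ and $np^3\ge\lambda$, then $\DG$ is simply connected, a.a.s.
\end{enumerate}
\end{theorem}

The assumption $np\ge 2\log n$ keeps us in the range where $\G$ is connected.

\begin{theorem}\label{lm}
Fix $\lambda>0$ and let $Y\in Y(n,p)$.
\begin{enumerate}
\item If $\lambda<27/256$ and $np^2\le\lambda$, then $\pi_1(Y)$ has an infinite hyperbolic quotient, a.a.s.
\item {\rm(Luria--Peled \cite{LP})} If $\lambda>27/256$ and $np^2\ge\lambda$, then $Y$ is simply connected, a.a.s.
\end{enumerate}
\end{theorem}

The constants have a simple meaning. Each interior vertex of a triangulated disc multiplies the expected number of copies of the disc by $np^2$ in $Y$ and by $np^3$ in $\DG$. There are about $(256/27)^j$ triangulations of a triangle with $j$ interior vertices. In a flag complex only those without separating triangles are needed, and there are about $(27/4)^j$ of these. What must be proved for the lower bounds is that large singular discs, which use the same triangle many times, cannot kill the group any earlier.

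We do not claim that the fundamental group is itself hyperbolic below the threshold, and we do not treat the critical values of $\lambda$. Theorems \ref{flag}(1) and \ref{lm}(1) are proved in \S\ref{below}, using the deterministic criterion of \S\ref{sparse}. A stronger form of Theorem \ref{flag}(2) is stated in \S\ref{products} and proved in \S\ref{above}.

\section{Sparse complexes and van Kampen diagrams}\label{sparse}

In this section $X$ is a finite connected simplicial complex of dimension at most two, $d\in\{2,3\}$, and $\mu>0$ is smaller than a suitable absolute constant. For a subcomplex $K$ with $v(K)$ vertices, $e(K)$ edges and $f(K)$ triangles, put
$$\rho(K)=d\,\chi(K)+2e(K)-3f(K).$$
Thus $\rho=3v-e$ when $d=3$, and $\rho=2v-f$ when $d=2$.

We identify a set $T$ of triangles with the subcomplex it generates, and write $|T|$ for the number of triangles. The \emph{degree} $\deg_Te$ of an edge is the number of triangles of $T$ containing it. Let
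$$\beta(T)=\sum_{e\text{ an edge of }T}|\deg_Te-2|.$$
The \emph{strong components} of $T$ are the classes of the equivalence relation generated by sharing an edge. Their number is denoted $c(T)$.

Let $P$ be an embedded edge path of length $\ell\ge0$. We say that $X$ is \emph{$\mu$-sparse at $P$} if every set $T$ of at most $\mu^{-10}$ triangles satisfies
\begin{equation}\label{eq:sparse}
\rho(T\cup P)-\rho(P)+\frac{\beta(T)}5+\frac{\ell+c(T)}{10}+1\ \ge\ 4\mu|T|.
\end{equation}

\begin{theorem}\label{criterion}
Suppose that the $1$-skeleton of $X$ has diameter at most $1/\mu$, and that $X$ is $\mu$-sparse at some vertex and at some path of length $\lfloor\mu^{-4}\rfloor$. Then $\pi_1(X)$ has an infinite hyperbolic quotient.
\end{theorem}

We assume these hypotheses for the rest of the section. A \emph{cluster} is a set $R$ of triangles with $c(R)=1$, $|R|\le3/\mu$ and
\begin{equation}\label{eq:cluster}
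\rho(R)+\beta(R)/5\le d+2\mu|R|.
\end{equation}
Let $\cR$ be a family of clusters, no two of which share an edge. Call an edge \emph{soft} if it belongs to a member of $\cR$, and \emph{hard} otherwise. Orient the hard edges and regard them as generators. A triangle with a hard side gives a relator of length at most three, obtained by reading its boundary and erasing the soft sides. No generator occurs twice in a relator.

For a set $Z$ of such triangles, let $Q(Z)$ be the group generated by all hard edges subject to the relators of $Z$. Let $Q$ be the group defined by all the relators. We call $Z$ \emph{irredundant} if none of its relators is a consequence of the others. This property passes to subsets. Let $L(Z)$ be the number of hard edges of degree one in $Z$, and put
$$B(Z)=\sum_{e\text{ hard}}\max(\deg_Ze-2,\,0),\qquad \Psi(Z)=L(Z)-\tfrac23B(Z).$$

\begin{lemma}\label{euler}
Let $Z$ be a set of triangles each having a hard side, let $F$ be a set of hard edges not belonging to $Z$, and let $R_1,\dots,R_k$ be distinct members of $\cR$ containing all soft edges of $Z$. Put $T=Z\cup\bigcup R_i$ and $K=T\cup F$. Let $\bar K$ be obtained from $K$ by collapsing each connected component of $\bigcup R_i$ to a point. If $s$ is the total number of soft sides of the triangles of $Z$, then
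$$\rho(K)+\frac{\beta(T)}5\le2\mu\sum|R_i|+d\,\chi(\bar K)+\frac65\Psi(Z)-\frac45s+2|F|.$$
\end{lemma}

\begin{proof}
The $R_i$ are connected and meet only in vertices, so $\chi(K)\le\chi(\bar K)+\sum(\chi(R_i)-1)$. Counting the sides of the triangles of $Z$ gives
$$2e(K)-3f(K)=\sum\big(2e(R_i)-3f(R_i)\big)+L(Z)-B(Z)-s+2|F|.$$
Also $\beta(T)\le\sum\beta(R_i)+L(Z)+B(Z)+s$. Combine these three relations and apply \eqref{eq:cluster} to each $R_i$.
\end{proof}

We now choose $\cR$ so that it absorbs every small set of relators with too few free edges.

\begin{lemma}\label{closure}
The family $\cR$ can be chosen so that $\Psi(Z)\ge\mu|Z|$ for every irredundant $Z$ with $|Z|\le\mu^{-8}$.
\end{lemma}

\begin{proof}
Start with $\cR$ empty. If the conclusion fails, choose an offending $Z$ that is minimal under inclusion. Since $\Psi$ is additive over sets with no hard edge in common, $Z$ is connected through hard edges. Let $R_1,\dots,R_k$ be the members of $\cR$ sharing an edge with $Z$, and put $R=Z\cup\bigcup R_i$. We show that $R$ is a cluster. Replacing the $R_i$ by $R$ then enlarges the set of soft edges, so the process terminates.

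Apply Lemma \ref{euler} with $F=\emptyset$. The complex $\bar K$ is connected. If $\chi(\bar K)\le1$, then \eqref{eq:cluster} follows from $\Psi(Z)<\mu|Z|$.

Otherwise $H_2(\bar K;\Z/2)\ne0$. A non-zero class is a subset of $Z$ in which every hard edge has even degree. Such a subset has $\Psi\le0$, so by minimality it is all of $Z$. Hence $\chi(\bar K)=2$, $L(Z)=0$, and $B=B(Z)$ is even. If $B+s\ge4$, then $2d-\frac45(B+s)\le d$ and \eqref{eq:cluster} again follows. We exclude the three remaining cases.

\emph{Case $B=0$.} Every hard edge of $Z$ has degree two. Gluing the $2$-cells of $\bar K$ along their edges gives a closed connected surface with the same edges and faces as $\bar K$, and at least as many vertices. Its Euler characteristic is at least two, so it is a sphere. Removing one face leaves a disc, which shows that the relator of this face is a consequence of the others. This contradicts irredundancy.

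\emph{Case $B=2$, $s=1$.} The mod $2$ boundary of $Z$ in $X$ would be a single edge, which is impossible.

\emph{Case $B=2$, $s=0$.} Here $\bar K=Z$, one edge has degree four, and all others have degree two. The link of an endpoint $x$ of the exceptional edge contains a figure eight. Pair off the four triangles at this edge according to the two loops of the figure eight, and glue the other edges as in $Z$. The resulting closed surface has one more edge than $Z$, and at least one more vertex because $x$ is split. It is connected by the minimality of $Z$. So it is a sphere, and we again contradict irredundancy.

This proves \eqref{eq:cluster}. Clearly $c(R)=1$ and $|R|\le\mu^{-8}(1+9/\mu)\le\mu^{-10}$. Sparseness at a vertex gives $\rho(R)+\beta(R)/5+2\ge4\mu|R|$. Comparing with \eqref{eq:cluster}, we get $|R|\le3/\mu$.
\end{proof}

Fix $\cR$ as in Lemma \ref{closure}. For a word $w$ that is trivial in $Q$, let $\Area(w)$ be the least number of faces in a van Kampen diagram for $w$.

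\begin{lemma}\label{local}
Suppose $\Area(w)\le\mu^{-8}$. Then $w$ is trivial in $Q(Z)$ for an irredundant set $Z$ with $|Z|\le\mu^{-8}$ and $L(Z)\le|w|$. Moreover,
\begin{equation}\label{eq:iso}
|w|\ge\mu\Area(w)^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
Among the triangles labelling a least-area diagram, choose a minimal subset $Z$ such that $w$ is trivial in $Q(Z)$. It is irredundant. Take a diagram for $w$ of least area over the relators of $Z$, and let $m(t)\ge1$ be the number of its faces labelled by $t\in Z$.

Fix a hard edge $e$. Let $m_1\ge m_2\ge\cdots$ be the multiplicities of the triangles of $Z$ containing $e$, padded with zeros, and let $w_e$ be the number of occurrences of $e^{\pm1}$ in $w$. Two faces with the same label cannot share an edge, since they would be mirror images and could be cancelled. Therefore
$$m_1\le w_e+m_2+m_3+\cdots.$$
In particular every hard edge of degree one occurs in $w$, so $L(Z)\le|w|$.

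Put $\phi(x)=x^{2/3}$. For $i\ge3$ and $m_2>0$ we have $\phi'(m_2)m_i\le\frac23\phi(m_i)$. By subadditivity and concavity of $\phi$,
\begin{equation}\label{eq:edge}
\phi(m_1)-\phi(m_2)-\frac23\sum_{i\ge3}\phi(m_i)\le\phi(w_e)\le w_e.
\end{equation}
Each set $Z_j=\{t:m(t)\ge j\}$ is irredundant, so $\mu|Z_j|\le\Psi(Z_j)$. Multiply this inequality by $\phi(j)-\phi(j-1)$ and sum over $j\ge1$. The left side becomes $\mu\sum_t\phi(m(t))$. The right side becomes the sum over all hard edges of the left side of \eqref{eq:edge}. Hence
$$|w|\ge\mu\sum_t\phi(m(t))\ge\mu\,\phi\Big(\sum_tm(t)\Big)\ge\mu\Area(w)^{2/3}.\qedhere$$
\end{proof}

The next lemma is a form of the local-to-global principle of Gromov \cite{Gr87} and Papasoglu \cite{Pap}. We prove the version we need, cutting a diagram as in \cite{LT}.

\begin{lemma}\label{global}
Inequality \eqref{eq:iso} holds for every word $w$ that is trivial in $Q$.
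\end{lemma}

\begin{proof}
We use induction on $A=\Area(w)$, and may assume $A>\mu^{-8}$. Let $D$ be a least-area diagram. Since $\phi$ is subadditive, we may assume that $D$ is a topological disc. Every proper subdisc of $D$ has least area for its boundary word, and so satisfies \eqref{eq:iso}.

Let $x$ be a vertex at distance $\delta\ge1$ from $\partial D$. Let $\cF_r$ be the set of faces having a vertex at distance less than $r$ from $x$, and put $a_r=|\cF_r|$. For $1\le r<\delta$ these faces miss $\partial D$. They are covered by the discs bounded by the outermost cycles of their frontier, so the frontier has at least $\mu a_r^{2/3}$ edges. Each such edge lies on a face of $\cF_{r+1}\setminus\cF_r$. Thus $a_{r+1}\ge a_r+\mu a_r^{2/3}/3$, which gives $a_{r+1}^{1/3}\ge a_r^{1/3}+\mu/10$. It follows that $\delta\le10A^{1/3}/\mu$.

Take a forest of shortest paths from the vertices of $D$ to $\partial D$. The interior edges outside the forest are dual to a tree on the faces, of valence at most three. Some edge of this tree divides the faces into sets of sizes $A_1,A_2\ge A/4$. The corresponding edge of $D$, together with the forest paths from its ends, contains a simple closed curve or a properly embedded arc separating these two sets. Its length is at most $21A^{1/3}/\mu\le\mu A^{2/3}/10$, because $A>\mu^{-8}$ and $\mu$ is small.

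A closed curve this short cannot enclose $A/4$ faces, by induction. So we have an arc, and it cuts $D$ into two discs. By induction,
$$|w|\ge\mu\big(A_1^{2/3}+A_2^{2/3}\big)-\tfrac15\mu A^{2/3}\ge\mu A^{2/3},$$
since $(1/4)^{2/3}+(3/4)^{2/3}>6/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Form $\bar X$ by collapsing each connected component of $\bigcup_{R\in\cR}R$ to a point and discarding the triangles without hard sides. Then $\pi_1(\bar X)$ is a quotient of $\pi_1(X)$. Identifying all vertices of $\bar X$ gives the presentation complex of $Q$, so $\pi_1(\bar X)$ is a free factor of $Q$. A subquadratic isoperimetric inequality implies hyperbolicity \cite{Gr87}, \cite{Bow}. Hence $Q$ and $\pi_1(\bar X)$ are hyperbolic. It remains to show that $\pi_1(\bar X)$ is infinite.

Let $P$ be a path of length $\ell=\lfloor\mu^{-4}\rfloor$ at which $X$ is sparse, and let $w_P$ be the word spelled by its hard edges. We claim that $w_P$ is not equal in $Q$ to any word $w'$ with $|w'|\le\ell/10$. Suppose otherwise. By Lemma \ref{global}, the word $w_Pw'^{-1}$ has area at most $\mu^{-8}$. Let $Z$ be given by Lemma \ref{local}.

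Divide $Z$ into classes connected through hard edges, and let $Z'$ be the union of the classes containing a hard edge of $P$. Then $\Psi(Z')\le L(Z)\le11\ell/10$. Let $F$ be the set of hard edges of $P$ not belonging to $Z$. Each of them has exponent sum zero in $w_Pw'^{-1}$ and therefore occurs in $w'$. So $|F|\le\ell/10$.

Apply Lemma \ref{euler} to $Z'$, $F$ and all members of $\cR$ sharing an edge with $Z'$ or $P$. Here $K=T\cup P$ is connected, $|T|\le\mu^{-10}$ and $c(T)\le\ell$. Every non-empty subset of $Z'$ has a hard edge of degree one, by Lemma \ref{closure}. Thus $H_2(\bar K;\Z/2)=0$ and $\chi(\bar K)\le1$. Since $\rho(P)=d+2\ell$, we obtain
$$\rho(T\cup P)-\rho(P)+\frac{\beta(T)}5\le2\mu|T|+\Big(\frac{66}{50}+\frac15-2\Big)\ell=2\mu|T|-\frac{12}{25}\ell.$$
This contradicts \eqref{eq:sparse} and proves the claim.

Now suppose that the universal cover of $\bar X$ is finite, and let $N$ be the diameter of its $1$-skeleton. By the claim, $N\ge\ell/10$. We find a fat triangle, as in \cite{BFT}. Choose vertices $x,y$ at distance $N$, and a middle vertex $z$ of a geodesic $[x,y]$. A deck transformation moves $x$ to within $1/\mu$ of $z$, so some vertex $z'$ has $\dist(z,z')\ge N-1/\mu$. If a vertex on a geodesic $[x,z']$ or $[y,z']$ is at distance $r$ from $z$, then
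$$N\ge(N/2-1-r)+(N-1/\mu-r).$$
Hence $r\ge r_0:=\lfloor N/5\rfloor$.

Put $g=\max(0,r_0-\dist(z,\cdot))$ and $h=\dist(x,\cdot)$. Assign to an oriented edge from $a$ to $b$ the number $\frac12(g(a)+g(b))(h(b)-h(a))$. These numbers sum to $r_0^2$ around the geodesic triangle $xyz'$, and to at most $3$ in absolute value around any $2$-cell. A van Kampen diagram over $Q$ for the triangle maps to the universal cover, because consecutive edges at each corner of the diagram meet in $\bar X$. Lemma \ref{global} now gives $r_0^2\le3(3N/\mu)^{3/2}$. So $N=O(\mu^{-3})$, contradicting $N\ge\ell/10$.
\end{proof}

\section{Proofs of Theorems \ref{flag}(1) and \ref{lm}(1)}\label{below}

The goal of this section is to show that both random complexes are sparse below the threshold. Put $\lambda_2=27/256$ and $\lambda_3=4/27$.

We recall Tutte's results \cite{Tut}. Let $\cT(x)$ be the generating function for simplicial triangulations of a fixed triangle, counted by interior vertices. Call a triangulation \emph{irreducible} if its only $3$-cycles are the faces and the boundary. Let $t_j$ be the number of irreducible ones with $j$ interior vertices, and put $\cI(z)=\sum_{j\ge1}t_jz^j$. Then $\cT$ has radius of convergence $27/256$, and
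\begin{equation}\label{eq:tutte}
\cT(27/256)=32/27,\qquad \cT(x)=1+\cT(x)\,\cI\big(x\cT(x)^2\big),\qquad t_j^{1/j}\to27/4.
\end{equation}
The middle identity expresses that a triangulation with an interior vertex arises uniquely by filling the $2j+1$ faces of an irreducible one.

Consider a triangulation $D$ of a triangle with $i(D)$ interior vertices and $m(D)\ge1$ marked faces. For $d=2$ we call every such $D$ \emph{admissible}. For $d=3$ we call $D$ admissible if every $3$-cycle enclosing a vertex also encloses a marked face.

\begin{lemma}\label{series}
If $\lambda<\lambda_d$, there is $u\in(0,1)$ such that the sum of $\lambda^{i(D)}u^{m(D)}$ over all admissible $D$ is finite.
\end{lemma}

\begin{proof}
For $d=2$ the sum is at most $(1+u)\cT(\lambda(1+u)^2)$, which is finite for small $u$.

Let $d=3$. Since $(27/256)(32/27)^2=4/27$, we have $\lambda=x\cT(x)^2$ for some $x<27/256$. Differentiating the identity in \eqref{eq:tutte} gives
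$$\cT'(x)\big(1-\cI(\lambda)-2\lambda\cI'(\lambda)\big)=\cT(x)^3\cI'(\lambda)>0.$$
The function $\Phi(y)=\sum_jt_j\lambda^j\big((1+y)^{2j+1}-1\big)$ is therefore analytic near $0$, with $\Phi(0)=0$ and $\Phi'(0)=\cI(\lambda)+2\lambda\cI'(\lambda)<1$. Choose $y\in(0,1)$ with $u:=y-\Phi(y)>0$.

An admissible $D$ is either a single marked face, or is obtained from an irreducible triangulation by replacing a non-empty set of faces with admissible triangulations. By induction on the depth of this recursion, all partial sums are at most $u+\Phi(y)=y$.
\end{proof}

The following theorem treats the two models together. Fix a path $P$ of length $\ell$ in the complete graph on $n$ vertices. For $d=3$, the \emph{random cells} are the edges outside $P$, and $X$ is the $2$-skeleton of the flag complex of the graph formed by $P$ and the random cells that are present. For $d=2$, the random cells are the triangles, and $X$ has a complete $1$-skeleton.

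\begin{theorem}\label{random}
For $\lambda<\lambda_d$ there is a constant $a\in(0,1)$ with the following property. Let $\mu=a/\log n$ and $0\le\ell\le\mu^{-4}$. Suppose that the random cells are present independently, each with probability at most $(\lambda/n)^{1/d}$. Then $X$ is $\mu$-sparse at $P$ with probability at least $1-n^{-1/4+o(1)}$.
\end{theorem}

\begin{proof}
Take $u$ from Lemma \ref{series}, and put $a=u/18$ and $\Lambda=\log\log n$. We bound the probability that there is a set $T$ violating \eqref{eq:sparse} with given values of
$$f=|T|,\qquad k_0=\beta(T)+\ell+c(T),\qquad r=\rho(T\cup P)-\rho(P).$$
The number of possible triples is polylogarithmic in $n$. For each of them $f\ge1$, $\log f=O(\Lambda)$, and
\begin{equation}\label{eq:violate}
r<4\mu f-k_0/10-1.
\end{equation}
Put $k=k_0+|r|$, $m=\lfloor uf/3\rfloor$ and $b=C(f\Lambda^{-2}+k\Lambda^3)$, where $C$ is a large constant.

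A \emph{chart} is a compact triangulated surface $S$, possibly disconnected and with multiple edges, together with $m$ marked triangles and a map $\varphi\colon S\to X$ taking triangles onto triangles. We require the following.
\begin{enumerate}
\item[(i)] Every component of $S$ is planar and has non-empty boundary. There are at most $f$ triangles and at most $b$ boundary edges.
\item[(ii)] Each interior vertex or edge of $S$ is the only preimage of its image, and this image does not lie in $P$. If $d=2$, then $\varphi$ is injective on triangles.
\item[(iii)] $\rho(\varphi(S)\cup P)-\rho(P)=r$.
\item[(iv)] If $d=3$, every disc in $S$ that is bounded by a $3$-cycle and has an interior vertex contains a marked triangle.
\end{enumerate}

\medskip\noindent\emph{Step 1: if $T$ exists, there are at least $\binom fm$ non-isomorphic charts.}
Take disjoint copies of the triangles of $T$ and glue them along the edges of degree two. This gives a surface $S_0$ with $b_0\le3\beta(T)$ boundary edges and at most $b_0+c(T)$ components. Let $g$ be its total Euler genus, and put $\nu=v(S_0)-v(T)\ge0$. Then
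$$\chi(T)+\nu-b_0\le\chi(S_0)\le2(b_0+c(T))-g.$$
We have $|d\chi(T)-\rho(T)|\le\beta(T)$ and $|\rho(T)-r|=O(\ell+1)$. Hence $g+\nu=O(k)$.

We make the surface planar by cutting, that is, by undoing some of the gluings. In the dual graph, which has valence at most three, grow a ball until the next layer has at most $\Lambda^{-2}$ times as many triangles as the ball. This happens at radius $O(\Lambda^3)$. Cut the ball off and repeat in what remains. In all we make $O(f\Lambda^{-2})$ cuts, and the Euler genera $g_i$ of the balls sum to at most $g$.

Cap off the boundary of the $i$th ball. The fundamental cycles of a shortest-path tree in its dual graph have length $O(\Lambda^3)$ and span the mod $2$ homology of the capped surface. Choose $g_i$ of them forming a basis, and cut all sides of the triangles through which they pass. Every remaining dual cycle is disjoint from this basis, hence null-homologous in the capped surface. So the mod $2$ intersection form vanishes on each remaining piece, and the pieces are planar. This takes $O(g\Lambda^3)$ cuts.

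Next cut along the edges of $P$, and along one edge of each closed component. Finally, cut along an edge at each interior vertex whose image lies in $P$ or is shared with another vertex of $S_0$. These are $O(k)$ further cuts. The resulting surface satisfies (i)--(iii).

Now mark any $m$ triangles. If $d=3$ and some disc violates (iv), replace it by a single unmarked triangle, which maps to $X$ by the flag condition. This deletes $j$ interior vertices and $3j$ interior edges for some $j\ge1$, so it preserves (i)--(iii). Repeat until (iv) holds. The marked triangles survive, so different markings give different charts.

\medskip\noindent\emph{Step 2: the expected number of charts is at most $n^{r/d}u^{-m}\exp(O(b\Lambda))$.}
Fix the marked surface $S$, and let $i(S)$ be its number of interior vertices. There are $\exp(O(b\Lambda))$ ways to prescribe which boundary vertices are identified with one another or with vertices of $P$. This determines the cells of $K=\varphi(S)\cup P$. If $K$ has $w$ random cells, then $r=d(v(K)-v(P))-w$. Euler's formula for $S$, with (i) and (ii), gives $w\ge d\,i(S)-2b$. The expected number of maps with the prescribed identifications is thus at most
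$$n^{v(K)-v(P)}(\lambda/n)^{w/d}\le n^{r/d}\lambda^{i(S)-b}.$$

It remains to sum $\lambda^{i(S)}$ over the marked surfaces that can occur. Subdivide every boundary edge of $S$ once, and subdivide every triangle with a boundary side by coning from its centre. Then cone off each boundary circle, and mark all the new triangles. By (ii), only boundary edges of $S$ can be multiple. So each component becomes a simplicial sphere. We have added $O(b)$ vertices and $O(b)$ marks.

Declare a new triangle of each sphere to be its outer face. By (iv), we obtain a sequence of at most $b$ admissible triangulations. The marked surface $S$ is recovered by specifying the added vertices, their types, and which subdivided triangles were marked. There are $\exp(O(b\Lambda))$ ways to do this. Lemma \ref{series} now gives $\sum_S\lambda^{i(S)}u^m\le\exp(O(b\Lambda))$, as required.

\medskip\noindent\emph{Step 3: conclusion.}
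We have $\binom fm\ge(3/u)^m$. By Markov's inequality, the logarithm of the probability that $T$ exists is at most
$$\frac rd\log n-m+O\big(f/\Lambda+k\Lambda^4\big)\ \le\ \Big(\frac rd+\varepsilon_n(|r|+k_0)\Big)\log n-\frac{uf}6+1,$$
where $\varepsilon_n\to0$. The coefficient of $\log n$ is increasing in $r$. By \eqref{eq:violate} it is at most $3\mu f-1/4$ for large $n$. Since $3\mu\log n=u/6$, the probability is $O(n^{-1/4})$. Summing over $f,k_0,r$ completes the proof.
\end{proof}

For Theorem \ref{lm}(1), take $d=2$ and apply Theorem \ref{random} to a fixed vertex and to a fixed path of length $\lfloor\mu^{-4}\rfloor$. The $1$-skeleton has diameter one, so Theorem \ref{criterion} applies.

For Theorem \ref{flag}(1), take $d=3$. Since $np\ge2\log n$, the graph $\G$ is a.a.s.\ connected with diameter at most $\log n$; see \cite{CL}. Theorem \ref{random} gives sparseness at a fixed vertex. Construct a path $P$ of length $\lfloor\mu^{-4}\rfloor$ by starting at the vertex $1$ and repeatedly moving to the least unused neighbour. Each step fails with probability at most $1/n$. Conditionally on $P$, the other edges are independent and each has probability $0$ or $p$. So Theorem \ref{random} gives sparseness at $P$, and Theorem \ref{criterion} applies again. \qed

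\section{Random graph products at infinity}\label{products}

The right-angled Artin group $A_\G$ is generated by the vertices of $\G$, with adjacent vertices commuting. The right-angled Coxeter group $W_\G$ is the quotient in which the generators have order two. These are the graph products of copies of $\Z$ and of $\Z/2$. The \emph{Bestvina--Brady group} $BB_\G$ is the kernel of the homomorphism $A_\G\to\Z$ sending every generator to $1$.

\begin{theorem}\label{groups}
Fix $\lambda>0$ and let $\G\in G(n,p)$, where $np\ge2\log n$ and $p$ is bounded away from $1$.
\begin{enumerate}
\item If $np^3\le\lambda<4/27$, then a.a.s.\ neither $W_\G$ nor $A_\G$ is simply connected at infinity, and $BB_\G$ is not finitely presented.
\item If $np^3\ge\lambda>4/27$, then a.a.s.\ both $W_\G$ and $A_\G$ are simply connected at infinity, and $BB_\G$ is finitely presented.
\end{enumerate}
\end{theorem}

For a set $\sigma$ of vertices, let $\DG-\sigma$ be the full subcomplex on the remaining vertices. We use three known criteria.
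\begin{itemize}
\item $W_\G$ is simply connected at infinity if and only if $\DG-\sigma$ is simply connected for every clique $\sigma$, including the empty one (\cite{DM}; see also \cite[Chapter 9]{Dav}).
\item For $n\ge3$, the group $A_\G$ is simply connected at infinity if and only if $\DG$ is simply connected and has no cut vertex \cite{BM}.
\item $BB_\G$ is finitely presented if and only if $\DG$ is simply connected \cite{BB}.
\end{itemize}
Part (1) follows at once from Theorem \ref{flag}(1). When $p$ is bounded away from $1$, all cliques have size $O(\log n)$, a.a.s. So part (2) follows from the next theorem, which also contains Theorem \ref{flag}(2).

\begin{theorem}\label{punctured}
Fix $\lambda>4/27$, and let $\G\in G(n,p)$ with $np^3\ge\lambda$. Then a.a.s.\ $\DG-\sigma$ is simply connected for every set $\sigma$ of at most $\log^{3/2}n$ vertices.
\end{theorem}

\section{Proof of Theorem \ref{punctured}}\label{above}

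Fix $\sigma$ and a cyclically ordered set $C_0$ of five vertices outside $\sigma$. We prove that, with probability at least $1-\exp(-\log^3n)$, the graph $\G$ contains all interior edges of some triangulated disc that is bounded by $C_0$ and avoids $\sigma$.

This suffices. By a union bound, a.a.s.\ every $5$-cycle in every $\DG-\sigma$ is contractible there. Also, a.a.s.\ any two vertices have at least $\log^2n$ common neighbours. So every $4$-cycle in $\DG-\sigma$ is homotopic to a $5$-cycle, and the $1$-skeleton has diameter at most two. Its fundamental group is then generated by loops of length at most five, all of which are contractible.

The event in question is increasing, so we may assume $np^3=\lambda$. Choose $\varepsilon>0$ with $(1-2\varepsilon)\lambda>4/27$, and put
$$v=\lfloor\log^{2/3}n\rfloor,\qquad k=\lfloor\log^{1/2}n\rfloor,\qquad n_0=\lceil(1-2\varepsilon)n\rceil,\qquad n_1=\lfloor\varepsilon n/6k\rfloor.$$
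Outside $\sigma\cup C_0$, choose a set $V_0$ of size $n_0$ and $5k+1$ further sets of size $n_1$, all disjoint. Our discs will consist of a long tube with $k$ quadrilateral holes, each filled by a triangulation with $v$ interior vertices. With these sizes, the choices within one hole, or within the tube, have entropy $o(\log n)$. The gain from all $k$ holes together is superpolynomial.

\medskip\noindent\emph{Fillings.}
Take an irreducible triangulation with $v-3$ interior vertices, and delete a specified outer edge. This gives a triangulated quadrilateral $x_1x_2x_3x_4$ without chords, in which every $3$-cycle is a face. Surround it by a new quadrilateral $o_1o_2o_3o_4$, joining $o_i$ to $x_i$ and $x_{i+1}$. Let $\cD$ be the set of the $t_{v-3}$ triangulations obtained in this way.

Each member of $\cD$ has $v$ interior vertices, which span a connected graph, and $3v+1$ interior edges. Every $3$-cycle is a face, and opposite corners have no common interior neighbour. Put
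$$\theta=|\cD|(n_0p^3)^v,\qquad q=|\cD|\,n_0^vp^{3v+1}=\theta p.$$
By \eqref{eq:tutte} we have $\exp(cv)\le\theta\le n^{o(1)}$ for some constant $c>0$.

\medskip\noindent\emph{The frame.}
Take concentric $5$-cycles $C_0,C_1,\dots,C_k$. Triangulate the annulus between consecutive cycles as an antiprism, so that each vertex of either cycle has two neighbours on the other. Cone off $C_k$ by a vertex, the \emph{apex}. Call this disc the \emph{full frame}. Delete one crossing edge from each annulus. The result is the \emph{frame}. It has $k$ quadrilateral holes, and $5k+1$ vertices and $14k+5$ edges outside $C_0$. Assign to each of these vertices its own set of size $n_1$.

A \emph{configuration} consists of a position for each of these vertices in its own set, a member of $\cD$ for each hole, and an injection of the $kv$ interior vertices of these fillings into $V_0$. We regard it as a set of edges, omitting those of $C_0$. Let $Y$ be the number of configurations contained in $\G$. Then
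$$\E Y=(1+o(1))\,n_1^{5k+1}p^{14k+5}q^k.$$
By Janson's inequality \cite[Theorem 2.18]{JLR}, it is enough to show that every configuration $F$ satisfies
\begin{equation}\label{eq:janson}
\frac1{\E Y}\sum_{F'\cap F\ne\emptyset}p^{|F'\setminus F|}\le\frac1{\log^3n}.
\end{equation}

\medskip\noindent\emph{Overlaps in one hole.}
Fix the position of the frame of $F'$, and consider one of its holes. We sum $p^{\#\{\text{edges not in }F\}}$ over the choices of a filling and of positions for its interior vertices, and divide by $q$.

Choices using no vertex of $F$ in the interior contribute at most $1$. Suppose instead that a non-empty set $I$ of interior vertices is placed on vertices of $F$, and that $h$ interior edges lie in $F$. There are at most $2^v(kv)^v=n^{o(1)}$ ways to choose $I$ and its image. So the choices with given $|I|$ and $h$ contribute at most $n^{o(1)-(3|I|-h)/3}$.

The $h$ edges, the four sides and a diagonal drawn outside form a simple planar graph on $|I|+4$ vertices. Thus $h\le3|I|+1$. If equality holds, this graph is a triangulation. Its inner faces are $3$-cycles of the filling, hence faces of the filling, so the whole filling lies in $F$. Since its interior is connected, it must then coincide with the filling of the same hole in $F$. There is at most one such choice, and it contributes $1/q$. As $1/q=n^{1/3-o(1)}$, the total for any hole is at most $2/q$.

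We can do better if a corner, say $o_1$, is not a vertex of $F$. Then the $h$ edges, the sides $o_2o_3$ and $o_3o_4$, and an outer edge $o_2o_4$ form a simple planar graph on $|I|+3\ge4$ vertices. It is not a triangulation, since $o_3$ is the only common neighbour of $o_2$ and $o_4$. So $h\le3|I|-1$. For such a hole, the choices with $I\ne\emptyset$ contribute at most $n^{-1/4}$.

\medskip\noindent\emph{Overlaps in the frame.}
Let $U$ be the set of frame vertices outside $C_0$ that have the same position in $F$ and $F'$. Let $e(U)$ be the number of frame edges spanned by $U\cup C_0$, not counting those of $C_0$. Define $e^+(U)$ in the same way for the full frame. Let $j(U)$ be the number of holes with all four corners in $U\cup C_0$. Then $e(U)+j(U)\le e^+(U)$.

If $U=\emptyset$, then $F'$ can share an edge with $F$ only by using a vertex of $F$ in $V_0$. This case contributes $O(kn^{-1/4})$ to the left side of \eqref{eq:janson}. A non-empty $U$ contributes at most $1+o(1)$ times
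\begin{equation}\label{eq:term}
n_1^{-|U|}p^{-e(U)}(2/q)^{j(U)}\le(n_1p^3)^{-|U|}\,p^{\delta(U)}\,(2/\theta)^{j(U)},
\end{equation}
where $\delta(U)=3|U|-e^+(U)$. Here $(n_1p^3)^{-1}=O(k)$, so $(n_1p^3)^{-|U|}=n^{o(1)}$. There are $n^{o(1)}$ sets $U$. Those with $\delta(U)\ge1$ therefore contribute $n^{-1/3+o(1)}$ in total.

Suppose that $\delta(U)\le0$. Put $U_0=C_0$ and $U_i=U\cap C_i$ for $i\ge1$. Let $\delta_i$ be $3|U_i|$ minus the number of edges of the full frame inside $U_i$ or between $U_i$ and $U_{i-1}$. Then $\delta_i\ge0$, with equality only if $U_i$ is empty or both $U_i$ and $U_{i-1}$ are whole cycles. We have $\delta(U)=\sum\delta_i$ if the apex is not in $U$, and $\delta(U)=\sum\delta_i+3-|U_k|$ if it is.

If the apex is not in $U$, all $\delta_i$ vanish. So $U=C_1\cup\dots\cup C_i$ for some $i\ge1$, and $j(U)=i$. By \eqref{eq:term}, these sets contribute at most $\sum_{i\ge1}\big(O(k^5)/\theta\big)^i=O(k^5/\theta)$.

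If the apex is in $U$, no $U_i$ is empty. Otherwise the part of $U$ beyond an empty $U_i$ would span a non-empty planar graph with no edges to the rest, and would add at least $3$ to $\delta(U)$, while the rest adds a non-negative amount. Since $3-|U_k|\ge-2$, at most two of the $\delta_i$ are non-zero. Hence $j(U)\ge k-2$, and also $\delta(U)\ge-2$. These sets contribute at most $n^{2/3+o(1)}\theta^{-(k-2)}$. This is $o(1/n)$, because $kv/\log n\to\infty$.

The left side of \eqref{eq:janson} is therefore $O(k^5/\theta+n^{-1/5})$, which is less than $\log^{-3}n$ for large $n$. This proves Theorem \ref{punctured}, and with it Theorems \ref{flag} and \ref{groups}. \qed

\end{document}
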